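\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Definite $4$-manifolds and smooth fibrations over the $2$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which closed, simply-connected $6$-manifolds are total spaces of smooth fibre bundles over $S^2$. We solve this problem completely when the intersection form of the prospective fibre is odd or definite. For definite forms, we prove that the constraints given by Donaldson's theorem and by families Seiberg--Witten theory are sufficient as well as necessary. For odd indefinite forms of every rank, we prove that there is no obstruction beyond the classical ones. We also settle even forms of signature zero, and even forms strictly above the $11/8$ line when the total space is spin. For non-spin total spaces with spin fibres, we obtain a further obstruction from the Bauer--Furuta invariant.
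\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Fibering over the $2$-sphere}

Let $M$ be a closed, oriented, simply-connected smooth $6$-manifold and let $u \in H^2(M;\Z)$. We say that $(M,u)$ {\em fibres} if there is a smooth fibre bundle $\pi : M \to S^2$ such that $u$ is the pullback of the positive generator of $H^2(S^2;\Z)$. The fibre $X$ is oriented so as to be Poincar\'e dual to $u$. This paper is concerned with deciding which pairs $(M,u)$ fibre.

Unless $M = S^3 \times S^3$, the fibre is necessarily simply-connected and $(M,u)$ satisfies the following classical conditions (Proposition \ref{prop:nec}).

\begin{definition}
The pair $(M,u)$ is {\em admissible} if:
\begin{itemize}
\item[(A1)] $H^3(M;\Z) = 0$,
\item[(A2)] $u$ is primitive and $u^2 = 0$,
\item[(A3)] the form $Q(x,y) = \int_M uxy$ on $L = H^2(M;\Z)/\Z u$ is unimodular,
\item[(A4)] $\int_M p_1 u = 3\sigma$, where $\sigma$ is the signature of $Q$ and $p_1 = p_1(M)$.
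\end{itemize}
We let $n$ denote the rank of $L$.
\end{definition}

If $(M,u)$ fibres, then $Q$ is the intersection form of the fibre. Replacing $u$ by $-u$ changes the sign of $Q$ and has no effect on whether the pair fibres.

The fibering problem was studied over the circle by Browder--Levine \cite{brle} and Farrell \cite{far}, and over higher dimensional spheres by Casson \cite{cas}. Their methods rest on high dimensional surgery and do not produce smooth bundles with $4$-dimensional fibres. In dimension $6$, Hambleton--Kreck \cite{hakr} used the form $Q$ to recognise products of a surface and a topological $4$-manifold. On the other hand, gauge theory places constraints on smooth families of $4$-manifolds \cite{bar1}, \cite{bako}, \cite{krmr}, \cite{lin}, \cite{lmr}. The work closest to ours is that of Baraglia \cite{bar2}, who found relations in the cohomology of any smooth family of definite $4$-manifolds. These results give necessary conditions. The question we address is whether the list of obstructions is complete.

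\subsection{Main results}

We begin with definite forms.

\begin{theorem}\label{thm:definite}
Let $(M,u)$ be admissible, with $Q$ positive definite of rank $n \ge 1$. The following are equivalent.
\begin{itemize}
\item[(1)] $(M,u)$ fibres.
\item[(2)] $(M,u)$ fibres with fibre $\#^n \CP^2$.
\item[(3)] There exist $x_1, \dots, x_n \in H^2(M;\Z)$ projecting to an orthonormal basis of $L$, such that
\begin{align}
\int_M x_i x_j x_k &= 0 \quad \text{for distinct } i,j,k, \label{equ:rel1} \\
\int_M p_1 x_i &= \int_M \Big( x_i^3 + 3 \sum_{j \neq i} x_i x_j^2 \Big) \quad \text{for all } i. \label{equ:rel2}
\end{align}
\end{itemize}
\end{theorem}

The implication $(1) \Rightarrow (3)$ is due to Donaldson \cite{don} and Baraglia \cite[Proposition 4.1]{bar2}. What is new is the converse, which holds integrally. Thus no further obstruction exists, not even a torsion one. It also follows that an exotic smooth structure on $\#^n\CP^2$, should there be one, gives no new total spaces over $S^2$.

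Equations (\ref{equ:rel1}) and (\ref{equ:rel2}) do not follow from admissibility. In Remark \ref{rem:examples} we give infinitely many admissible pairs which have the cohomology ring of $\CP^2 \times S^2$ and do not fibre. As soon as the form is indefinite, this phenomenon disappears.

\begin{theorem}\label{thm:odd}
Let $(M,u)$ be admissible, with $Q$ odd of type $(p,q)$, where $p,q \ge 1$. Then $(M,u)$ fibres with fibre $\#^p \CP^2 \#^q \overline{\CP^2}$.
\end{theorem}

The form $Q$ is odd precisely when $w_2(M)$ is neither $0$ nor $u$ mod $2$. Hence these two theorems settle the fibering problem over $S^2$ for every simply-connected $6$-manifold with $w_2(M)^2 \neq 0$. For even forms we have the following result, in which the smooth structure of the fibre can be prescribed.

\begin{theorem}\label{thm:even}
Let $(M,u)$ be admissible, with $Q$ even. Let $X = X_0 \# (S^2 \times S^2)$ be a closed, simply-connected smooth $4$-manifold with intersection form $Q$.
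\begin{itemize}
\item[(1)] If $M$ is spin, then $(M,u)$ fibres with fibre $X$.
\item[(2)] If $M$ is not spin, then $(M,u)$ fibres with fibre $X$ if and only if some smooth $X$-bundle over $S^2$ has non-spin total space.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:even}
Let $(M,u)$ be admissible, with $Q$ even. Then $(M,u)$ fibres in each of the following cases:
\begin{itemize}
\item[(1)] $\sigma = 0$,
\item[(2)] $M$ is spin, $16$ divides $\sigma$ and $n > \frac{11}{8}|\sigma|$.
\end{itemize}
\end{corollary}

The divisibility of $\sigma$ is necessary by Rokhlin's theorem. Our last result, together with Remark \ref{rem:nonspin}, shows that the assumption that $M$ is spin cannot be removed from (2).

\begin{theorem}\label{thm:twisted}
Let $(M,u)$ be admissible, with $Q$ even and $|\sigma| = 16k$, where $k$ is odd. If $M$ is not spin and $(M,u)$ fibres, then $n \ge 20k+6$.
\end{theorem}

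For $k=1$, this excludes every fibre homeomorphic to $K3$ or to $K3 \# (S^2 \times S^2)$. The first case was known \cite{bako}, \cite{krmr}, \cite{lmr}. For the standard smooth structure, the second case follows from Lin's theorem on the boundary Dehn twist \cite{lin}.

We do not settle the remaining cases. These all have $Q$ even and indefinite with $\sigma \neq 0$, and either $n \le \frac{11}{8}|\sigma|$ or $M$ non-spin. For $n < \frac{11}{8}|\sigma|$, the question of whether any such pair fibres is equivalent to the $11/8$ conjecture for simply-connected $4$-manifolds.

\subsection{Idea behind main results}

By the classification of $6$-manifolds, an admissible pair is determined by $Q$, by $w_2(M)$ and by the Dirac index
\[
P(c) = \frac{1}{48}\int_M (c^3 - p_1 c),
\]
which we view as an odd cubic polynomial on the characteristic vectors of $L$. The polynomials coming from smooth $X$-bundles form a group $\cR(X)$, and the problem is to compute this group.

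If $M$ fibres, then $P(c)$ is the first Chern class of a families index. For a definite fibre, Seiberg--Witten theory forces this class to vanish at the shortest characteristic vectors. These are the vertices of the cube $\{\pm 1\}^n$, so $P$ lies in the ideal generated by the $c_i^2 - 1$. Now a fibrewise connected sum with a $\CP^2$-bundle contributes a multiple of $c_i^2-1$. It turns out that the multiples obtained in this way are exactly those permitted by integrality, which proves Theorem \ref{thm:definite}.

An indefinite fibre contains additional spheres of square $\pm 1$, and also essential spheres of square $0$. Each of these gives a family whose polynomial we can compute. The spheres of square $\pm 1$ account for the cubic terms on the cube. The linear terms come from comparing a sphere of square $0$ with a sphere representing twice its class.

\subsection{Outline of paper}
In \textsection\ref{sec:admissible} we express the classification of admissible pairs in terms of the polynomial $P$. The gauge theory is in \textsection\ref{sec:bf}, which includes the proof of Theorem \ref{thm:twisted}. In \textsection\ref{sec:constructions} we construct the families that we need. Theorem \ref{thm:definite} is proved in \textsection\ref{sec:definite}, Theorem \ref{thm:odd} in \textsection\ref{sec:odd} and Theorem \ref{thm:even} in \textsection\ref{sec:even}.

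\section{Admissible $6$-manifolds}\label{sec:admissible}

All manifolds are smooth and oriented, and cohomology has integer coefficients unless stated otherwise. We write $x \cdot y$ for $Q(x,y)$. For a closed, simply-connected $4$-manifold $X$ we identify $H_2(X)$ with $H^2(X)$.

\begin{proposition}\label{prop:nec}
Suppose that $(M,u)$ fibres with fibre $X$ and that $M$ is not diffeomorphic to $S^3 \times S^3$. Then $X$ is simply-connected, $(M,u)$ is admissible and restriction identifies $(L,Q)$ with the intersection form of $X$.
\end{proposition}
\begin{proof}
The homotopy exact sequence shows that $X$ is connected and that $\pi_1(X)$ is generated by the orbit of a point under the clutching loop. As in \cite{lmr}, we use Gottlieb's theorem \cite[Theorem IV.1]{got} that such an orbit is null-homotopic unless $\chi(X) = 0$.

Suppose that $\pi_1(X) \neq 1$. Then $\chi(X) = 0$, so $\pi_1(X)$ is infinite cyclic and $b_2(X)=0$. Since $H_2(X) \cong H^2(X)$ is torsion-free, it vanishes. The Wang sequence
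\[
H_2(X) \to H_2(M) \to H_0(X) \to H_1(X) \to 0
\]
gives $H_2(M) = 0$. Since $\chi(M) = 0$, we get $M \cong S^3 \times S^3$ by \cite{wal2}, contrary to assumption.

So $X$ is simply-connected and the Leray--Serre spectral sequence is concentrated in even degrees. This gives (A1), (A2) and $L \cong H^2(X)$. Since $X$ is dual to $u$ and has trivial normal bundle, (A3) and (A4) follow from Poincar\'e duality and the signature theorem for $X$.
\end{proof}

We use the following form of the classification of $6$-manifolds. Note that $H^3(M) = 0$ implies that the homology of $M$ is torsion-free.

\begin{theorem}[Wall \cite{wal2}, Jupp \cite{jup}, Zhubr \cite{zhu}]\label{thm:class}
Let $M,M'$ be closed, simply-connected $6$-manifolds with vanishing $H^3$. An isomorphism $H^2(M') \to H^2(M)$ is induced by an orientation preserving diffeomorphism if and only if it preserves the triple cup product, the linear form $x \mapsto \int p_1 x$ and $w_2$.

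Let $H$ be a finitely generated free abelian group, with an integral symmetric trilinear form $\mu$, an integral linear form $p$ and an element $w \in H/2H$. These data are realised by such a manifold if and only if $\mu(c,c,c) \equiv p(c) \pmod{48}$ for all $c \in H$ reducing to $w$.
\end{theorem}

Let $(M,u)$ be admissible. A {\em marking} is a homomorphism $s : L \to H^2(M)$ splitting the projection. It determines a rational polynomial on $L$,
\[
P_{M,s}(c) = \frac{1}{48} \int_M \left( s(c)^3 - p_1 s(c) \right).
\]
The Wu formula gives $w_2(M) xu = Sq^2(xu) = x^2u$ mod $2$ for $x \in H^2(M)$. So there is a unique $\varepsilon \in \{0,1\}$ such that
\[
w_2(M) = s(c) + \varepsilon u \pmod 2
\]
for all characteristic $c \in L$. We call $\varepsilon$ the {\em type} of the marking.

Every other marking has the form $s'(x) = s(x) + (x \cdot y)u$ for some $y \in L$. From (A2) and (A4) we find
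\begin{equation}\label{equ:shift}
P_{M,s'}(c) = P_{M,s}(c) + \frac{(c \cdot y)(c \cdot c - \sigma)}{16}, \qquad \varepsilon' \equiv \varepsilon + y \cdot y \pmod 2.
\end{equation}
Hence a marking of type $0$ exists whenever $Q$ is odd. If $Q$ is even, then all markings have type $0$ when $M$ is spin, and type $1$ otherwise.

Let $\cP(L)$ denote the group of odd rational polynomials of degree at most $3$ on $L$ which are integer valued on characteristic vectors. Applying the congruence of Theorem \ref{thm:class} to $s(c) + \varepsilon u$ gives
\begin{equation}\label{equ:integral}
P_{M,s}(c) + \varepsilon \, \frac{c \cdot c - \sigma}{16} \in \Z \quad \text{for all characteristic } c.
\end{equation}
In particular, $P_{M,s} \in \cP(L)$ if $s$ has type $0$.

\begin{proposition}\label{prop:recog}
Let $(M,u)$ be admissible with a marking $s$. Let $E \to S^2$ be a smooth bundle with simply-connected fibre $X$ and a marking $s_E$ of the same type as $s$. Suppose that some isometry $L \cong H^2(X)$ identifies $P_{M,s}$ with $P_{E,s_E}$. Then $(M,u)$ fibres with fibre $X$.
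\end{proposition}
\begin{proof}
We have $H^2(M) = s(L) \oplus \Z u$. The cubic and linear parts of $P_{M,s}$ determine the triple product and $p_1$ on $s(L)$. The triple products involving $u$, and $\int_M p_1 u$, are determined by $Q$. The class $w_2(M)$ is determined by $Q$ and the type. The same holds for $E$. So Theorem \ref{thm:class} gives a diffeomorphism $M \to E$ under which $u$ corresponds to the class of the fibre.
\end{proof}

For a closed, simply-connected $4$-manifold $X$, a {\em marked family} is a smooth bundle $E \to S^2$, together with an identification of one fibre with $X$ and a marking $s : H^2(X) \to H^2(E)$. We define
\[
\cR(X) = \{ P_{E,s} \mid (E,s) \text{ is a marked family of type } 0 \} \subseteq \cP(H^2(X)).
\]

\section{Families Bauer--Furuta theory}\label{sec:bf}

The following result is proved by comparing $S^1$-equivariant Euler classes under a finite dimensional approximation of the Seiberg--Witten equations.

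\begin{theorem}[Baraglia {\cite[Theorem 3.1]{bar2}}]\label{thm:bar}
Let $E \to B$ be a smooth family of simply-connected, positive definite $4$-manifolds over a compact base, with a spin$^c$-structure on its vertical tangent bundle. If the families Dirac index $D \in K^0(B)$ has virtual rank $d$, then $c_j(D) = 0$ for $j > d$.
\end{theorem}

\begin{proposition}\label{prop:vanish}
Let $X$ be simply-connected and positive definite with $b_2(X) = n$. If $P \in \cR(X)$, then $P(c) = 0$ for every characteristic $c$ with $c \cdot c = n$.
\end{proposition}
\begin{proof}
Write $P = P_{E,s}$ with $s$ of type $0$. The vertical tangent bundle is stably isomorphic to $TE$, so it has a spin$^c$-structure with first Chern class $s(c)$. By the families index theorem, the index $D$ has rank $(c \cdot c - n)/8 = 0$ and $\int_{S^2} c_1(D) = P(c)$. Now apply Theorem \ref{thm:bar}.
\end{proof}

For Theorem \ref{thm:twisted} we adapt Furuta's $K$-theoretic degree argument \cite{fur}, which was extended to spin families in \cite{bar1}. When the vertical tangent bundle is not spin, the $Pin(2)$-symmetry is twisted over the base, as in \cite{lmr}. We handle the twisting by pulling back to $S^3$.

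\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Let $M \to S^2$ be a bundle with fibre $X$. We may assume that $\sigma = -16k$. Since $n = 16k + 2b_+$, where $b_+ = b_+(X)$, we must show that $b_+ \ge 2k+3$. By Donaldson's theorem, $b_+ \ge 1$.

Let $E \to S^3$ be the pullback of $M$ under the Hopf map. Let $T$ be the double cover of the circle group which acts freely on $S^3$ and on $E$. Since $w_2(M) = u$ and $u$ pulls back to zero, the vertical tangent bundle of $E$ has a spin structure, to which the action of $T$ lifts. The element $-1 \in T$ acts as $-1$ on spinors, for otherwise the spin structure would descend to $M$.

Put $\Gamma = T \times Pin(2)$. We take a finite dimensional approximation of the families Seiberg--Witten equations \cite{bafu}, \cite{szy}, \cite{bako}, making all choices $T$-invariant. This gives a $\Gamma$-equivariant map of fibrewise one-point compactifications over $S^3$,
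\[
\phi : S^{V \oplus U} \to S^{V' \oplus U \oplus H^+},
\]
whose restriction to $S^U$ is the inclusion. Here $V, V'$ are quaternionic bundles of ranks $a, a-k$ on which $-1 \in T$ acts as $-1$. The real bundles $U$ and $H^+$ are pulled back from $S^2$, and $Pin(2)$ acts on them through its sign character $w$. The element $(-1,-1) \in \Gamma$ acts trivially on both spaces.

The bundle $H^+$ is trivial of rank $b_+$, because $S^2$ is simply-connected. After stabilising, we can take $U$ to be trivial of even rank. We enlarge $H^+$ to a trivial bundle of rank $2m$, where $m = \lceil b_+/2 \rceil$. Both are then sums of copies of the complex representation $w$.

The bundle $V$ corresponds to a principal $Sp(a)/\{\pm 1\}$-bundle over $S^2$ which does not lift to $Sp(a)$. There is only one such bundle. Hence $V \cong S^3 \times \mathbb{H}^a$, with $T$ acting on the left and $Pin(2)$ acting on the right. As a complex representation, $\mathbb{H}^a = (t \otimes h)^{\oplus a}$, where $t$ and $h$ are the standard representations of $T$ and $Pin(2)$. The same applies to $V'$.

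We have
\[
K_\Gamma(S^3) = A \otimes R(Pin(2)), \qquad A = \Z[t,t^{-1}]/(t^2-1)^2.
\]
Under $\phi$, the $K$-theoretic Thom class of the target pulls back to $\beta$ times the Thom class of the source, for some $\beta \in K_\Gamma(S^3)$. Restricting to $S^U$ gives
\begin{equation}\label{equ:degree}
\beta \, (1 - th + t^2)^a = (1-w)^m (1 - th + t^2)^{a-k}.
\end{equation}
Restrict this equation from $Pin(2)$ to $S^1$. The right hand side becomes zero. The class $1-th+t^2$ becomes a Laurent polynomial over $A$ with invertible leading coefficient, so it is not a zero divisor. Therefore $\beta$ restricts to zero, which means that $\beta = \gamma(1-w)$ for some $\gamma \in A$. Since $(-1,-1)$ acts trivially, $\gamma$ involves only even powers of $t$. Thus $\gamma \in \Z[z]/(z^2)$, where $z = t^2-1$.

Finally, take the trace of (\ref{equ:degree}) at $j \in Pin(2)$. This sends $h$ to $0$ and $w$ to $-1$. Solving for $\gamma$ in $\mathbb{Q}[z]/(z^2)$, we get
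\[
\gamma = 2^{m-1}(2+z)^{-k} = 2^{m-k-1} - k \, 2^{m-k-2} z.
\]
Since $k$ is odd and $\gamma$ is integral, $m \ge k+2$. So $b_+ \ge 2m-1 \ge 2k+3$.
\end{proof}

\section{Constructions of families}\label{sec:constructions}

All of our families are obtained by the following gluing. Let $M_1, M_2$ be closed $6$-manifolds. Let $N$ be a compact, simply-connected $6$-manifold, embedded in $M_1$ preserving orientation and in $M_2$ reversing orientation. Form $M$ by removing the interior of $N$ from each $M_i$ and identifying the boundaries.

\begin{lemma}\label{lem:glue}
Classes $x_i \in H^2(M_i)$ which agree on $N$ determine a class $x \in H^2(M)$, depending linearly on $(x_1,x_2)$ and restricting to $x_i$ on $M_i \setminus N$. It satisfies
\[
\int_M (x^3 - p_1 x) = \sum_{i=1}^2 \int_{M_i} (x_i^3 - p_1 x_i).
\]
If each $x_i$ reduces to $w_2(M_i)$, then $x$ reduces to $w_2(M)$.
\end{lemma}
\begin{proof}
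Gluing $M_1 \times [0,1]$ to $M_2 \times [0,1]$ along $N \times \{1\}$ gives an oriented cobordism $W$ from $M_1 \sqcup M_2$ to $M$. By the Mayer--Vietoris sequence, $H^2(W)$ is the group of pairs of classes which agree on $N$. The same is true with $\Z_2$ coefficients. Define $x$ by restriction from $W$. The lemma follows because the characteristic classes of $W$ restrict to those of its boundary, and $\partial W$ is null-homologous.
\end{proof}

In the rest of this section, $X$ and $X_0$ are closed, simply-connected $4$-manifolds.

\begin{lemma}\label{lem:group}
Given two marked families with fibre $X$, there is a third whose polynomial is the sum of their polynomials and whose type is the sum of their types mod $2$. Moreover, $\cR(X)$ is a subgroup of $\cP(H^2(X))$.
\end{lemma}
\begin{proof}
Take the fibre sum, that is, apply Lemma \ref{lem:glue} with $N = X \times D^2$. The pairs $(s_1(x),s_2(x))$ define a marking, and each of $(u_1,0)$, $(0,u_2)$ gives the class of the fibre. This proves the first statement. The product family has polynomial $0$. Reversing the orientation of the base changes the sign of the polynomial and preserves the type.
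\end{proof}

We regard a polynomial on $H^2(X)$ as a polynomial on $H^2(X \# X_0)$ by orthogonal projection.

\begin{lemma}\label{lem:sum}
We have $\cR(X) \subseteq \cR(X \# X_0)$.
\end{lemma}
\begin{proof}
Let $(E,s)$ be a marked family of type $0$ with fibre $X$. Since $X$ is simply-connected, $E$ has a section, and its homology class can be changed by any element of $\pi_2(X) = H_2(X)$. So there is a section $\gamma$ on which all the classes $s(x)$ vanish. As $s$ has type $0$, the class $w_2(E)$ also vanishes on $\gamma$. Hence the normal bundle of $\gamma$ is trivial.

Take the fibrewise connected sum of $E$ and $X_0 \times S^2$ along $\gamma$ and a constant section. Glue $s(x)$ to the pullback of $x_0 \in H^2(X_0)$, noting that both classes vanish on $N = D^4 \times S^2$. By Lemma \ref{lem:glue}, this gives a marking of type $0$ whose polynomial is $P_{E,s} + 0$.
\end{proof}

The next construction is a fibrewise connected sum with a projective bundle. Such sums were used for $\CP^2 \# \CP^2$ in \cite[\textsection 7]{bar2}. We need to allow the section to have an arbitrary homology class.

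\begin{proposition}\label{prop:blowup}
Let $v \in H_2(X)$ be represented by an embedded sphere with $v \cdot v = \pm 1$. Let $a \in H_2(X)$ be orthogonal to $v$ and let $k \equiv a \cdot a \pmod 2$. Then $\cR(X)$ contains the polynomial
\[
\frac{ \left( (c \cdot v)^2 - 1 \right) \left( 3 \, c \cdot a + k \, c \cdot v \right) }{48}.
\]
\end{proposition}
\begin{proof}
Reversing the orientation of $X$ does not change the group $\cR(X)$, so we may assume that $v \cdot v = 1$. Then $X = X' \# \CP^2$, where $X'$ is simply-connected and $a \in H_2(X')$.

Let $F \to S^2$ be the bundle of lines in $\mathbb{C} \oplus \mathbb{C} \oplus \mathcal{O}(-k)$. Let $y$ be the first Chern class of the dual of the tautological line bundle. The standard formulas for projective bundles give
\[
\int_F y^2u = 1, \quad \int_F y^3 = k, \quad p_1(F) = 3y^2 - 2kuy, \quad w_2(F) = y + ku.
\]
In particular, $\int_F p_1 y = k$ and $\int_F p_1 u = 3$. Therefore
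\begin{equation}\label{equ:proj}
\int_F \left( (my + lu)^3 - p_1 (my+lu) \right) = (m^2-1)(3l + km)
\end{equation}
for all integers $m,l$. The first summand $\mathbb{C}$ gives a section $\gamma_0$ of $F$. The class $y$ vanishes on $\gamma_0$, and the normal bundle of $\gamma_0$ has $w_2 = k$.

Let $\gamma$ be the section of $X' \times S^2$ given by the graph of a map $S^2 \to X'$ representing $a$. Its normal bundle has $w_2 = a \cdot a = k$ mod $2$. Oriented rank $4$ bundles over $S^2$ are classified by $w_2$. So we can form the fibrewise connected sum of $X' \times S^2$ and $F$ along $\gamma$ and $\gamma_0$, which has fibre $X$.

Write $x \in H^2(X)$ as $x' + mv$ with $x' \in H^2(X')$. Define $s(x)$ by gluing the pullback of $x'$ to $my + (x \cdot a)u$. These two classes take the same value $x \cdot a$ on the sections, so they agree on the region of gluing. If $x$ is characteristic, then $m$ is odd and $x \cdot a \equiv k$, so both classes reduce to $w_2$. Hence $s$ has type $0$. The product $X' \times S^2$ contributes zero to $P_{E,s}$, so the result follows from (\ref{equ:proj}).
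\end{proof}

Set
\[
f(t) = \frac{t^3-t}{6},
\]
and note the identity
\begin{equation}\label{equ:double}
f(2t) - 8f(t) = t.
\end{equation}

\begin{proposition}\label{prop:zero}
Let $a \in H_2(X)$ be represented by an embedded sphere with $a \cdot a = 0$. Then $\cR(X)$ contains $f(c \cdot a/2)$ and $c \cdot a/2$.
\end{proposition}
\begin{proof}
Let $S^2 \times D^2 \subset X$ be a tubular neighbourhood of the sphere. Inside $X \times S^2$ it gives a trivial $S^2$-bundle over $D^2 \times S^2$. Choose a small $4$-ball in the interior of $D^2 \times S^2$, disjoint from $D^2 \times \{b\}$ for some $b \in S^2$. Let $N \cong S^2 \times D^4$ be its preimage. We also embed $N$ in $\CP^3$, as the preimage of a $4$-ball under the twistor fibration $\CP^3 \to S^4$.

Gluing along $N$ replaces the trivial $S^2$-bundle over $D^2 \times S^2$ by another $S^2$-bundle, which agrees with it outside the ball. So the resulting manifold $E$ still has a submersion to $S^2$, and the fibre over $b$ is $X$.

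The twistor fibres are lines. Hence we can define $s(x)$ by gluing the pullback of $x$ to $(x \cdot a)y$, where $y$ is a generator of $H^2(\CP^3)$. If $c$ is characteristic, then $c \cdot a$ is even. As $\CP^3$ is spin, $s$ has type $0$. Using $p_1(\CP^3) = 4y^2$, we find
\[
P_{E,s}(c) = \pm \frac{(c \cdot a)^3 - 4 \, c \cdot a}{48} = \pm f(c \cdot a/2).
\]

Tubing together two parallel copies of the sphere gives an embedded sphere of square zero representing $2a$. So $f(c \cdot a) \in \cR(X)$ as well, and (\ref{equ:double}) gives $c \cdot a/2 \in \cR(X)$.
\end{proof}

\section{Definite fibres}\label{sec:definite}

In this section and the next, $X = \#^p \CP^2 \#^q \overline{\CP^2}$ and $n = p+q$. Let $e_1, \dots, e_n$ be the standard basis of $L = H^2(X)$, represented by disjoint spheres, and set $c_i = c \cdot e_i$. A vector $c$ is characteristic if and only if all the $c_i$ are odd. We refer to $\{ c \mid c_i = \pm 1 \text{ for all } i \}$ as the {\em cube}. Let $\cP_0 \subseteq \cP(L)$ be the subgroup of polynomials which vanish on the cube.

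A polynomial is {\em multilinear} if it has degree at most one in each $c_i$. Such a polynomial is determined by its values on the cube. Since every $P \in \cP(L)$ has only terms of degree $1$ and $3$, we can write
\begin{equation}\label{equ:division}
P = \sum_{i=1}^n \frac{c_i^2-1}{8} \, \ell_i + r(P),
\end{equation}
where the $\ell_i$ are rational linear forms and $r(P)$ is the multilinear polynomial which agrees with $P$ on the cube.

\begin{proposition}\label{prop:p0}
We have $\cP_0 \subseteq \cR(X)$.
\end{proposition}
\begin{proof}
Let $P \in \cP_0$, so that $r(P) = 0$. Fix $i$ and write
\[
\ell_i = \frac{1}{6} \Big( k c_i + 3 \sum_{j \neq i} a_j c_j \Big)
\]
with $k, a_j \in \mathbb{Q}$. Evaluate (\ref{equ:division}) at a vector with $c_i = 3$ and $c_j = \pm 1$ for all $j \neq i$. Only the $i$-th term survives, so
\[
\frac{1}{2} \Big( k + \sum_{j \neq i} \pm a_j \Big) \in \Z
\]
for every choice of signs. Changing one sign shows that each $a_j$ is an integer. It follows that $k$ is an integer congruent to $\sum_j a_j$ mod $2$.

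Put $a = \sum_{j \neq i} a_j e_j$. Then $k \equiv a \cdot a \pmod 2$, and the $i$-th term of (\ref{equ:division}) is the polynomial of Proposition \ref{prop:blowup} with $v = e_i$. Summing over $i$ gives $P \in \cR(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:definite}]
Suppose that $L$ has an orthonormal basis $e_1, \dots, e_n$. Let $s$ be a marking and put $x_i = s(e_i)$. For $c$ in the cube, we have
\[
48 P_{M,s}(c) = \sum_i c_i \int_M \Big( x_i^3 + 3\sum_{j \neq i} x_i x_j^2 - p_1 x_i \Big) + 6 \sum_{i<j<k} c_i c_j c_k \int_M x_i x_j x_k.
\]
So (\ref{equ:rel1}) and (\ref{equ:rel2}) hold if and only if $P_{M,s}$ vanishes on the cube. By (\ref{equ:shift}) this condition is independent of the marking, because $c \cdot c = \sigma$ on the cube. We may therefore take $s$ to have type $0$.

If (1) holds, then the fibre is simply-connected by Proposition \ref{prop:nec}. Donaldson's theorem \cite{don} provides an orthonormal basis, and Proposition \ref{prop:vanish} gives (3).

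If (3) holds, then $P_{M,s} \in \cP_0$. By Proposition \ref{prop:p0} we have $P_{M,s} \in \cR(\#^n \CP^2)$, so (2) follows from Proposition \ref{prop:recog}. Clearly (2) implies (1).
\end{proof}

\begin{remark}\label{rem:examples}
Let $k \in \Z$ and consider the ring $\Z[x,u]/(x^3,u^2)$, with
\[
\int x^2u = 1, \quad w_2 = x, \quad p_1 = 3x^2 + 48k \, xu.
\]
If $c = mx + 2lu$ with $m$ odd, then $\int (c^3 - p_1c) = 6l(m^2-1) - 48km$ is divisible by $48$. So these data are realised by a manifold $M_k$, and $(M_k,u)$ is admissible. The only primitive classes of square zero are $\pm u$, and (\ref{equ:rel2}) reads $48k = 0$. Hence for $k \neq 0$, the manifold $M_k$ is not the total space of any smooth bundle over $S^2$.
\end{remark}

\section{Odd indefinite fibres}\label{sec:odd}

We keep the notation of \textsection\ref{sec:definite} and now assume that $p,q \ge 1$.

\begin{proposition}\label{prop:odd}
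We have $\cR(X) = \cP(L)$.
\end{proposition}
\begin{proof}
For $P \in \cP(L)$, write
\[
r(P) = \frac{1}{8} \sum_{i<j<k} a_{ijk} \, c_i c_j c_k + (\text{linear terms}),
\]
with $a_{ijk}$ symmetric in its indices. Put $t_i = (c_i+1)/2$. Then $r(P)$ is multilinear in the $t_i$ and is integer valued on $\{0,1\}^n$, so its coefficients in these variables are integers. In particular $r(P) \in \cP(L)$, and $P - r(P) \in \cP_0$.

The coefficient of $t_it_jt_k$ in $r(P)$ is $a_{ijk}$, and the coefficient of $t_it_j$ is $-\frac{1}{2}\sum_{k \neq i,j} a_{ijk}$. Consider the formal sum of triples
\[
\alpha(P) = \sum_{i<j<k} a_{ijk} \, [\{i,j,k\}].
\]
We have just shown that it has integer coefficients, and that mod $2$ it is a $2$-cycle in the simplex with vertices $1, \dots, n$. Let $Z$ be the group of all formal sums with these two properties. Since the simplex is acyclic, $Z$ is generated by the elements
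\[
2[I] \quad (|I| = 3), \qquad \partial J = \sum_{I \subset J, \, |I| = 3} [I] \quad (|J| = 4).
\]

We claim that $\alpha(\cR(X)) = Z$. Call a set of indices {\em mixed} if $e_i \cdot e_i$ takes both signs on it. Let $I = \{i,j,k\}$ be mixed. Tubing together the three corresponding spheres gives an embedded sphere in the class $v = e_i+e_j+e_k$, and $v \cdot v = \pm 1$. Put $m = c \cdot v = c_i+c_j+c_k$. On the cube we have
\[
m^3 - m = 6m + 6c_ic_jc_k, \qquad m^2 - 1 = 2 + 2(c_ic_j + c_ic_k + c_jc_k).
\]
By Proposition \ref{prop:blowup}, $\cR(X)$ contains
\[
\frac{m^3-m}{24} \quad \text{and} \quad \frac{(m^2-1)(3c_l + m)}{48} \quad \text{for each } l \notin I.
\]
Their images under $\alpha$ are $2[I]$ and $\partial(I \cup \{l\})$. Every mixed quadruple contains a mixed triple. So $\alpha(\cR(X))$ contains $2[I]$ and $\partial J$ whenever $I$ and $J$ are mixed.

If $I$ is not mixed, adjoin an index of the opposite sign to obtain a mixed quadruple $J$. The other three triples in $J$ are mixed, so by considering $2\partial J$ we get $2[I] \in \alpha(\cR(X))$. If $J$ is not mixed, adjoin an index of the opposite sign to obtain a set $K$ of size five. The sum of $\partial J'$ over all quadruples $J' \subset K$ is divisible by $2$, and every $J' \neq J$ is mixed. So $\partial J \in \alpha(\cR(X))$, which proves the claim.

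By the claim and Proposition \ref{prop:p0}, every element of $\cP(L)$ is congruent modulo $\cR(X)$ to a linear element of $\cP(L)$. These have the form $\frac{1}{2}\sum_i b_i c_i$, where the $b_i$ are integers with even sum. If $\{i,j\}$ is mixed, then $e_i \pm e_j$ is represented by an embedded sphere of square zero. Hence $(c_i \pm c_j)/2 \in \cR(X)$ by Proposition \ref{prop:zero}. The mixed pairs are the edges of a connected graph on $\{1,\dots,n\}$, so these polynomials generate all the linear elements of $\cP(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
An odd indefinite unimodular form is diagonalisable, so $L \cong H^2(X)$. Choose a marking $s$ of type $0$. Then $P_{M,s} \in \cP(L) = \cR(X)$, and Proposition \ref{prop:recog} applies.
\end{proof}

\section{Spin fibres}\label{sec:even}

Now let $L$ be even. The characteristic vectors are $c = 2x$ with $x \in L$, and we regard elements of $\cP(L)$ as functions of $x$. For $y \in L$, we use the same letter $y$ for the linear function $x \mapsto x \cdot y$. Juxtaposition denotes the product of functions. Set
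\[
\Delta(y,z) = \frac{yz(y+z)}{2}.
\]
Then
\begin{equation}\label{equ:diff}
f(y+z) = f(y) + f(z) + \Delta(y,z), \qquad \Delta(y, z+z') = \Delta(y,z) + \Delta(y,z') + yzz'.
\end{equation}

\begin{lemma}\label{lem:gens}
Let $y_1, \dots, y_n$ be a basis of $L$. Then $\cP(L)$ is generated by the polynomials $y_i$, $f(y_i)$, $\Delta(y_i,y_j)$ and $y_iy_jy_k$, where the indices need not be distinct.
\end{lemma}
\begin{proof}
Since $L$ is unimodular, the functions $y_i$ are integral coordinates on $L$. Taking third differences shows that the cubic part of $P \in \cP(L)$ is
\[
\sum_i \alpha_i \frac{y_i^3}{6} + \sum_{i \neq j} \beta_{ij} \frac{y_i^2y_j}{2} + \sum_{i<j<k} \gamma_{ijk} \, y_iy_jy_k,
\]
with $\alpha_i, \beta_{ij}, \gamma_{ijk} \in \Z$. If $\delta_1, \dots, \delta_n$ is the dual basis, then
\[
P(\delta_i + \delta_j) - P(\delta_i) - P(\delta_j) = (\beta_{ij} + \beta_{ji})/2
\]
for $i \neq j$. So $\beta_{ij} \equiv \beta_{ji} \pmod 2$. We can therefore remove the cubic part by subtracting generators. What remains is linear and integer valued.
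\end{proof}

Let $X$ be simply-connected and spin. Applying (\ref{equ:shift}) to the product family gives
\begin{equation}\label{equ:product}
y \left( \frac{x \cdot x}{2} - \frac{\sigma(X)}{8} \right) \in \cR(X) \quad \text{for all } y \in H^2(X).
\end{equation}
Let $a,b$ denote the classes of the two factors of $S^2 \times S^2$.

\begin{lemma}\label{lem:s2s2}
We have $\cR(S^2 \times S^2) = \cP(H^2(S^2 \times S^2))$.
\end{lemma}
\begin{proof}
Proposition \ref{prop:zero} gives $a$, $b$, $f(a)$ and $f(b)$, hence also $a^3$ and $b^3$. Since $x \cdot x/2 = ab$, Equation (\ref{equ:product}) gives $a^2b$ and $ab^2$. It remains to obtain $\Delta(a,b)$.

Let $E$ be the fibre product of two copies of $\mathbb{P}(\mathbb{C} \oplus \mathcal{O}(-1)) \to S^2$. Its cohomology is generated by $u, \xi_1, \xi_2$, with $\xi_i^2 = u\xi_i$ and $\int_E u\xi_1\xi_2 = 1$. The vertical tangent bundle is a sum of two line bundles with Chern classes $2\xi_i - u$. So $E$ is spin and $p_1(E) = 0$. For the marking $s(x) = a\xi_1 + b\xi_2$, we find
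\[
P_{E,s} = \frac{8}{48} \int_E (a\xi_1 + b\xi_2)^3 = \Delta(a,b). \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:even}
Let $X = X_0 \# (S^2 \times S^2)$ be closed, simply-connected and spin, and let $L = H^2(X)$. Then $\cR(X) = \cP(L)$.
\end{proposition}
\begin{proof}
Write $L_0 = H^2(X_0)$, and let $\equiv$ denote congruence modulo $\cR(X)$. By Lemmas \ref{lem:sum} and \ref{lem:s2s2}, every element of $\cP(L)$ which depends only on $a$ and $b$ is congruent to $0$.

Let $v \in L_0$. We produce another $S^2 \times S^2$ summand of $X$, using the arguments of Wall \cite{wal1} and Norman \cite{nor}. Represent $v$ by an immersed sphere in $X_0$ and tube it to $S^2 \times \{pt\}$. The result meets $B = \{pt\} \times S^2$ transversely in one point. Remove each of its double points by tubing into a parallel copy of $B$. This gives an embedded sphere $A$ in the class $a+v+kb$, for some $k$, which still meets $B$ once. A regular neighbourhood of $A \cup B$ is a punctured $S^2$-bundle over $S^2$, and this bundle is trivial because $X$ is spin.

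So $X$ has an $S^2 \times S^2$ summand whose second homology is spanned by $a+v$ and $b$. Applying Lemmas \ref{lem:sum} and \ref{lem:s2s2} to this summand, we get
\[
f(a+z) \equiv 0 \quad \text{for all } z \in L_0 \oplus \Z b.
\]
Taking first, second and third differences by means of (\ref{equ:diff}) gives
\begin{equation}\label{equ:three}
f(z) + \Delta(a,z) \equiv 0, \qquad \Delta(z,z') + azz' \equiv 0, \qquad zz'z'' \equiv 0
\end{equation}
for all $z,z',z'' \in L_0 \oplus \Z b$. The same congruences hold with the roles of $a$ and $b$ exchanged.

Next, apply (\ref{equ:product}) with $y = v$ to both $X$ and $X_0$. By Lemma \ref{lem:sum}, both polynomials lie in $\cR(X)$. Their difference is $abv$, so $abv \equiv 0$. Together with the third congruence in (\ref{equ:three}) and its counterpart, this shows that all products of three elements of $L$ are congruent to $0$.

The second congruence and its counterpart now give
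\[
\Delta(v,v') \equiv \Delta(b,v) \equiv \Delta(a,v) \equiv 0
\]
for all $v,v' \in L_0$. The first congruence gives $f(v) \equiv 0$ for all $v \in L_0$, and then $v \equiv 0$ by (\ref{equ:double}). We have obtained all the generators of Lemma \ref{lem:gens}, for a basis consisting of $a$, $b$ and a basis of $L_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
Choose a marking $s$ of $(M,u)$ and an isometry $L \cong H^2(X)$. If $M$ is spin, then $s$ has type $0$ and $P_{M,s} \in \cP(L)$. So (1) follows from Propositions \ref{prop:even} and \ref{prop:recog}.

If $M$ is not spin, then the condition in (2) is clearly necessary. Conversely, let $(E,s_E)$ be a marked family with fibre $X$ and non-spin total space. Both $s$ and $s_E$ have type $1$, so by (\ref{equ:integral}) we have
\[
P_{M,s} - P_{E,s_E} \in \cP(L) = \cR(X).
\]
By Lemma \ref{lem:group}, there is a marked family of type $1$ with polynomial $P_{M,s}$. Proposition \ref{prop:recog} completes the proof.
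\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:even}]
If $n=0$, then Proposition \ref{prop:recog} shows that $M$ is one of the two linear $S^4$-bundles over $S^2$. So assume that $n > 0$. After possibly replacing $u$ by $-u$, in both cases $Q$ is the intersection form of $X = \#^k K3 \, \#^l (S^2 \times S^2)$ for some $k \ge 0$, $l \ge 1$. If $M$ is spin, we apply Theorem \ref{thm:even} (1).

Otherwise we are in case (1), so $k=0$. Let $S^1$ act on $S^2 \times S^2$ by rotating one factor. Taking equivariant connected sums gives an action on $X$, which has a fixed point with tangent representation $\mathbb{C} \oplus \mathbb{R}^2$. The family $S^3 \times_{S^1} X \to S^2$ therefore has a section with normal bundle $\mathcal{O}(\pm 1) \oplus \mathbb{R}^2$, so its total space is not spin. Now apply Theorem \ref{thm:even} (2).
\end{proof}

\begin{remark}\label{rem:nonspin}
Every even unimodular lattice $L$ with $\sigma$ divisible by $16$ comes from an admissible pair with $M$ non-spin. Indeed, write $x \cdot x/2 = \sum_{i \le j} q_{ij} y_iy_j$ in integral coordinates. On $L \oplus \Z u$, take $w = u$ and define the cubic and linear forms at $x + ru$ to be
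\[
3\sum_{i \le j} q_{ij} y_i^2y_j + 3r \, x \cdot x \quad \text{and} \quad 3\sigma r.
\]
The congruence of Theorem \ref{thm:class} holds because $y_i^2y_j \equiv y_iy_j \pmod 2$. If $L$ is the intersection form of $K3 \# (S^2 \times S^2)$, then $n = 24 > \frac{11}{8}|\sigma|$, but by Theorem \ref{thm:twisted} the resulting pair does not fibre.
\end{remark}

\end{document}
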